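\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ord}{{\rm ord}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\A}{{\bf A}}
\newcommand{\Gm}{{\bf G}_m}
\newcommand{\Ql}{{\bf Q}_\ell}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}}

\begin{document}

\title{Mirror Congruence For Fano Varieties And\\
Facial Decomposition Of Exponential Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf 0. Introduction}

\bigskip
Arithmetic mirror symmetry asks what the two members of a mirror
pair have in common over a finite field. For Calabi-Yau pairs
obtained by taking a quotient, Fu and Wan [FW] proved that the
numbers of ${\bf F}_q$-points agree modulo $q$. Such a congruence
sees only the Frobenius eigenvalues of slope less than $1$. Wan's
mirror conjecture for the higher slopes [W2] concerns generic members
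of the two families. The mirror of a Fano variety is a variety with a
function, and its arithmetic is carried by exponential sums. We show
that here there is a mirror congruence in all slopes, with no
genericity assumption. It follows from a general theorem: along its
Hodge polygon, the $L$-function of an exponential sum is congruent to
an $L$-function built from the leading terms at infinity.

Let ${\cal O}$ be the ring of integers of a finite extension $E$ of
${\bf Q}_p$, with residue field $k={\bf F}_q$, and embed
$\overline E$ in ${\bf C}$. Put $k_a={\bf F}_{q^a}$. Let $\ord_q$ be
the valuation of $\overline{\bf Q}_p$ with $\ord_q(q)=1$, and let $\m$
be its maximal ideal. Fix a nontrivial character
$\psi:k\to\overline{\bf Q}_p^\ast$ and put
$\psi_a=\psi\circ\Tr_{k_a/k}$.

Let $X$ be a smooth projective ${\cal O}$-scheme, $D=\bigcup D_i$ a
relative strict normal crossing divisor, $U=X-D$, and
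$f:X\to{\bf P}^1_{\cal O}$ a morphism with
$f^\ast(\infty)=\sum e_iD_i$, $e_i\geq 0$. If the nonzero $e_i$ are
prime to $p$, we say that $(U,f)$ has {\it good reduction}. By
resolution of singularities, any function on a smooth
quasi-projective variety over a number field has good reduction at
almost all primes.

Throughout, $I$ runs over the nonempty sets of indices $i$ with
$e_i>0$. Let $D_I^\circ$ be the locus of points lying on $D_i$ exactly
for $i\in I$. Let $N_I$ be the product over $D_I^\circ$ of the normal
bundles of the $D_i$ $(i\in I)$, each with its zero section removed.
If $f=u\prod_{i\in I}x_i^{-e_i}$ in local equations $x_i$ for the
$D_i$, then $u|_{D_I^\circ}\prod_{i\in I}(dx_i)^{-e_i}$ defines a
function $f_I:N_I\to\Gm$, the {\it leading term} of $f$ along
$D_I^\circ$. Set
\begin{align*}
S_a&=\sum_{x\in U(k_a)}\psi_a(f(x)),\\
S_a^\infty&=\#U(k_a)+\sum_I(-1)^{|I|-1}
\sum_{y\in N_I(k_a)}\bigl(\psi_a(f_I(y))-1\bigr),
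\end{align*}
and let $L(T)=\exp(\sum S_aT^a/a)$ and
$L^\infty(T)=\exp(\sum S_a^\infty T^a/a)$. Each $f_I$ is a monomial on
the fibers of $N_I$. So $S_a^\infty$ involves only $\#U(k_a)$, Gauss
sums, and multiplicative character sums on the boundary strata.

Let $H^i_c(U,f)$ be the de Rham cohomology with compact support of
the connection $d+df$ on $U_{\bf C}$. It carries the irregular Hodge
filtration, a decreasing filtration indexed by ${\bf Q}$ ([Y]). Its
jumps, counted with multiplicity, will be called the {\it Hodge
slopes}. The central result of the paper reads as follows.

\head{Theorem 0.1.} Suppose $(U,f)$ has good reduction and
$H^i_c(U,f)=0$ for $i\neq n$. Let $\lambda_1\leq\cdots\leq\lambda_b$
be the Hodge slopes of $H^n_c(U,f)$, and put
$h_r=\lambda_1+\cdots+\lambda_r$. Then
$$L(T)^{(-1)^{n-1}}=\sum_{r=0}^b c_rT^r,\qquad
L^\infty(T)^{(-1)^{n-1}}=\sum_{r=0}^b c_r^\infty T^r$$
are polynomials of degree $b$. For every $r$, both $c_r$ and
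$c_r^\infty$ have valuation at least $h_r$, and if $m$ is the
denominator of $h_r$, then
$$\ord_q\bigl(c_r^m-(c_r^\infty)^m\bigr)>mh_r.$$
If $m$ divides $p-1$, then $\ord_q(c_r-c_r^\infty)>h_r$. In
particular, the Newton polygons of the two polynomials meet the Hodge
polygon in exactly the same set of points.

\bigskip
Here the Hodge polygon joins the points $(r,h_r)$. We call $L$ or
$L^\infty$ {\it ordinary} if its Newton polygon is the Hodge polygon.
Thus $L$ is ordinary if and only if $L^\infty$ is.

Results of this kind were known on tori and on curves. For
nondegenerate Laurent polynomials, the Hodge bound is due to Adolphson
and Sperber [AS], and the reduction of ordinarity to leading terms is
Wan's facial decomposition theorem [W1]. On curves, the Hodge bound is
due to Kramer-Miller [KM], and a local criterion for the polygons to
touch was found by Kramer-Miller and Upton [KU], who also treat
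characters of any $p$-power order. To compare, let $U$ be a curve with
$s$ punctures, all of them poles of $f$. Then $L^\infty$ is the
product of the numerator of the zeta function of $X$, of
$((1-T)(1-qT))^{s-1}$, and of the $L$-functions of the $s$ leading
monomials on $\A^1$. Theorem 0.1 provides such a criterion in every
dimension.

\bigskip
Its principal application is to Landau-Ginzburg models. Let
$Y=f^{-1}(\A^1)\subset X$, and for large $t\in{\bf C}$ consider the
relative singular cohomology
$$M_t=H^n\bigl(Y,(Y-U)\cup f^{-1}(t)\bigr).$$
When $f$ is proper on $U$, this is $H^n(U,f^{-1}(t))$. As in [Sh], we
say that $(U,f)$ is of {\it Hodge-Tate type} if the monodromy of $M_t$
around $\infty$ is unipotent and its limit mixed Hodge structure has
only types $(i,i)$.

\head{Theorem 0.2.} In the situation of Theorem 0.1, suppose $(U,f)$
is of Hodge-Tate type. Then the $\lambda_j$ are integers, the limit
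mixed Hodge structure has types $(\lambda_j,\lambda_j)$, and
$$L^\infty(T)^{(-1)^{n-1}}=\prod_{j=1}^b(1-\zeta_jq^{\lambda_j}T),
\qquad L(T)^{(-1)^{n-1}}=\prod_{j=1}^b(1-\alpha_jT),$$
where the $\zeta_j$ are roots of unity and
$$\alpha_j\equiv\zeta_jq^{\lambda_j}\pmod{q^{\lambda_j}\m}.$$
In particular, $L$ is ordinary.

\bigskip
Let $F$ be a smooth Fano variety with $h^{i,j}(F)=0$ for $i\neq j$.
Call $(U,f)$ a {\it Hodge-theoretic mirror} of $F$ if its cohomology
lies in a single degree $n$, it is of Hodge-Tate type, and the type
$(i,i)$ occurs $b_{2i}(F)$ times in the limit. This is the relation
between $F$ and its mirror predicted in [KKP].

\head{Corollary 0.3.} Let $F$ and $(X,D,f)$ be defined over a number
field, and suppose $(U,f)$ is a Hodge-theoretic mirror of $F$. After a
finite extension of the number field, the following holds for every
prime of good reduction of $F$ and $(X,D,f)$, and every $\psi$. We can
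write
$$Z(F,T)^{-1}=\prod_j(1-\beta_jT),\qquad
L(T)^{(-1)^{n-1}}=\prod_j(1-\alpha_jT)$$
with $\alpha_j\equiv\beta_j\pmod{\beta_j\m}$ for all $j$. Moreover
$\#F(k_a)=\sum_jq^{a\,\ord_q(\alpha_j)}$.

\bigskip
For $F={\bf P}^n$, this is Sperber's congruence for Kloosterman sums
[Sp]. Ordinarity of Kloosterman sums for reductive groups was proved
by Xu and Zhu [XZ]. Another example is the mirror of a del Pezzo
surface of degree $d\geq 2$, for which $X$ is a rational elliptic
surface and $D$ is a fiber of type $I_d$ ([AKO]). There $L^\infty$ is
simply the zeta function of $U$, by Lemma 1.6 below. Bai, Pomerleano
and Seidel [BPS] conjecture that the Betti numbers of $F$ give the
slopes of a Frobenius structure on its quantum connection. Corollary
0.3 contains the corresponding statement on the other side of the
mirror.

\bigskip
A second application concerns simple poles. Call a smooth projective
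${\cal O}$-scheme ordinary if the Newton polygons of its special fiber
are the Hodge polygons of its generic fiber.

\head{Theorem 0.4.} (i) In the situation of Theorem 0.1, suppose all
$e_i\leq 1$. If $X$ and all intersections of the $D_i$ are ordinary,
then $L$ is ordinary.

(ii) Let $P$ and $Q$ be forms of the same degree on
${\bf P}^n_{\cal O}$, $n\geq 2$, such that $D=\{Q=0\}$ and
$B=\{P=Q=0\}$ are smooth over ${\cal O}$, of codimensions $1$ and $2$.
Then the $L$-function of $P/Q$ on ${\bf P}^n-D$ is ordinary if and
only if $D$ and $B$ are ordinary.

\bigskip
Our proof needs the cohomology to lie in one degree. For this reason
it does not reach Fano varieties with Hodge numbers off the diagonal.
Note also that Corollary 0.3 takes the Hodge-theoretic mirror relation
as its hypothesis.

The proof uses no Dwork operator. As in [FW], we count points on the
quotient by a finite group and apply the inequality between Newton and
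Hodge polygons. The coefficient $c_r$ is an exponential sum on
$\Sym^rU$. When $h_r$ is an integer, all fibers of the function on
$\Sym^rU$, including the nearby fibers at infinity, have the same
number of points modulo $q^{h_r}$. The congruence then comes from
$\psi\equiv1\pmod\m$. The sheaves without cohomology used below go back
to Katz and to Kontsevich and Soibelman [KS], and $S_a^\infty$ is
modeled on the nearby fiber of Denef and Loeser [DL].

\bigskip
\bigskip
\centerline{\bf 1. Proof of the Theorems}

\bigskip
We begin by enlarging the class of objects. Fix a prime $\ell\neq p$
with $\ell>b$, and identify $\overline{\bf Q}_\ell$ with
$\overline{\bf Q}_p$. Frobenius always means geometric Frobenius. The
trace on a complex is the alternating sum of the traces on its
cohomology, and a complex is called lisse if its cohomology sheaves
are. We write ULA for universally locally acyclic. This refers to the
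evident ${\bf Z}_\ell$-forms of our complexes; only symmetric groups
${\mathfrak S}_r$ with $r<\ell$ will occur.

A {\it pair} $(V,g)$ is a quasi-projective ${\cal O}$-scheme $V$ with a
morphism $g:V\to\A^1_{\cal O}$. The product of two pairs is
$(V\times V',g+g')$, and $\Sym^r(V,g)$ is $V^r/{\mathfrak S}_r$ with the
function $g(x_1)+\cdots+g(x_r)$. Put $K=Rg_!\Ql$. The pair is
{\it admissible} if $K$ is ULA over ${\cal O}$ and is lisse outside a
closed subscheme $\Sigma\subset\A^1_{\cal O}$ which is finite over
${\cal O}$.

We use the following consequence of Abhyankar's lemma. Let $Z$ be
smooth over ${\cal O}$, and let a lisse complex be given on the
complement of $\{\infty\}\times Z$ in one of its neighborhoods in
${\bf P}^1\times Z$. Then the complex is tame along
$\{\infty\}\times Z$, its extensions by $j_!$ and $Rj_\ast$ are ULA over
$Z$, and they commute with base change ([SGA 1] XIII; [SGA $4\frac12$]
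Th.\ finitude, Appendice).

\head{Lemma 1.1.} A pair with good reduction is admissible. Products
and symmetric powers of admissible pairs are admissible.

\head{Proof.} Let $(U,f)$ have good reduction. The extension by zero
of $\Ql$ from $U$ to $Y$ is ULA over ${\cal O}$, and $Y\to\A^1$ is
proper. So $K$ is ULA. Let $X'$ be $X$ or an intersection of components
$D_i$ with $e_i=0$. The logarithmic form $df/f$ on $X'$ has unit
residues $-e_i$ along the poles. Hence the locus where
$f:X'\cap Y\to\A^1$ is not smooth misses a neighborhood of
$f^{-1}(\infty)$, and is closed in $X$. Let $\Sigma$ be the union of
the images of these loci. It is closed in ${\bf P}^1_{\cal O}$ and
misses $\infty$, so it is finite over ${\cal O}$. Outside $\Sigma$, the
map $Y\to\A^1$ is smooth and proper and $Y-U$ has relative normal
crossings. So $K$ is lisse there.

For a product, the complex attached to the pair is
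$R{\rm pr}_{2\ast}{\cal K}$, where ${\cal K}$ is the extension by zero
of $K(x)\otimes K'(t-x)$ from $\A^1_x\times\A^1_t$ to
${\bf P}^1\times\A^1_t$. The loci $x\in\Sigma$ and $t-x\in\Sigma'$ are
finite over $\A^1_t$, so they miss a neighborhood of $x=\infty$. In
that neighborhood ${\cal K}$ is ULA over $\A^1_t$, and hence over
${\cal O}$. On $\A^1\times\A^1$ it is an external product of ULA
complexes, so it is ULA over ${\cal O}$ everywhere. Let $\Sigma''$ be
the image of $\Sigma\times\Sigma'$ under addition. Near a point with
$t\notin\Sigma''$, one of the two factors is lisse and the other is a
base change of $K$ or $K'$ to $\A^1_t$. So ${\cal K}$ is ULA over
$\A^1_t-\Sigma''$. Since ${\rm pr}_2$ is proper, the product is
admissible.

The complex attached to $\Sym^r(V,g)$ is the
${\mathfrak S}_r$-invariant direct summand of the one attached to
$(V,g)^r$. The last assertion follows.

\bigskip
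Next we define $S_a^\infty$ for any admissible pair. Restriction to
$k((1/t))$ is an equivalence between lisse sheaves on ${\bf G}_{m,k}$
tame at $0$ and $\infty$, and tame representations of the Galois group
of $k((1/t))$. The same is true at $0$. For $x\in k_a^\ast$, let
$\Phi_x$ be a Frobenius element in the tame Galois group of
$k_a((1/t))$ which fixes a compatible system of roots $(t/x)^{1/e}$,
$p\nmid e$. Under the equivalence, $\Phi_x$ corresponds to Frobenius at
the point $x$. Let $K_\infty$ be the restriction of $K$ to $k((1/t))$,
which is tame. Put
$$\nu_a(x)=\#g^{-1}(x)(k_a),\qquad
\nu_a^\infty(x)=\Tr(\Phi_x,K_\infty).$$
The exponential sum of $(V,g)$ over $k_a$ is given by the first of the
following formulas, and we take the second as a definition:
\begin{equation}
\begin{aligned}
S_a(V)&=\#V(k_a)+\sum_{x\in k_a^\ast}\nu_a(x)(\psi_a(x)-1),\\
S_a^\infty(V)&=\#V(k_a)+\sum_{x\in k_a^\ast}\nu^\infty_a(x)(\psi_a(x)-1).
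\end{aligned}
\end{equation}
Let ${\cal L}_\psi$ be the Artin-Schreier sheaf and let
$\eta={\rm Spec}\,k((s))$. Choose a Frobenius element $\Phi$ in the
Galois group of $\eta$ which fixes a compatible system of roots
$s^{1/e}$, $p\nmid e$.

\head{Lemma 1.2.} (i) For an admissible pair, we have
$$S_a^\infty(V)=\Tr\bigl(\Phi^a,
R\Gamma_c(V_{\bar\eta},{\cal L}_\psi(sg))\bigr).$$
Hence $S_a^\infty$, like $S_a$, is multiplicative in products of pairs.

(ii) For a pair with good reduction, (1) agrees with the definition of
$S_a^\infty$ in the introduction.

\head{Proof.} (i) We work in the Grothendieck group of sheaves on
$\A^1_k$. Let $K'$ be the class whose restriction to $\Gm$ is the tame
lisse extension of $K_\infty$, and whose stalk at $0$ is chosen so that
$R\Gamma_c(\A^1_{\bar k},K')$ and $R\Gamma_c(\A^1_{\bar k},K)$ have the
same class as Frobenius modules. Its trace function is $\nu_a^\infty$
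on $k_a^\ast$, and has total sum $\#V(k_a)$ on $k_a$. Write
$$\widehat K=R{\rm pr}_{2!}({\rm pr}_1^\ast K\otimes{\cal L}_\psi(st)).$$
By (1), $S_a^\infty(V)$ is the trace of Frobenius over $k_a$ on the
stalk of $\widehat{K'}$ at $s=1$.

Apply the vanishing cycle sequence to
${\bf P}^1\times\A^1_s\to\A^1_s$ at $s=0$. There are no vanishing
cycles at finite $t$, since ${\rm pr}_1^\ast K$ is ULA over $\A^1_s$.
Those at $t=\infty$ form Laumon's local Fourier transform
${\cal F}^{(\infty,0')}$ of $K_\infty$, an exact functor ([L] 2.3, 2.4).
So the class of the Galois module $\widehat K_{\bar\eta}$ depends only on
the classes of $R\Gamma_c(\A^1_{\bar k},K)$ and of $K_\infty$. It
therefore equals the class of $\widehat{K'}_{\bar\eta}$.

Geometrically, the sheaves making up $K'$ are successive extensions of
Kummer sheaves and of sheaves supported at $0$. Their Fourier
transforms are lisse and tame on $\Gm$. So the trace of $\Phi^a$ on
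$\widehat{K'}_{\bar\eta}$ is the trace of Frobenius over $k_a$ at $s=1$.
This gives the formula, and multiplicativity follows from the K\"unneth
formula.

(ii) It is enough to show that
\begin{equation}
\nu_a^\infty(x)=\sum_I(-1)^{|I|-1}\#f_I^{-1}(x)(k_a).
\end{equation}
By proper base change and the trace formula, the left side is the sum,
over the $k_a$-points $y$ of $f^{-1}(\infty)$, of the trace of $\Phi_x$
on the nearby cycles at $y$ of the extension by zero of $\Ql$. These
nearby cycles are tame, because $p\nmid e_i$, and their stalks are
known ([SGA 7] I 3.3, [N]). They vanish if $y$ lies on a component with
$e_i=0$. If $y\in D_I^\circ$, then $f$ is \'etale locally a constant
times a monomial, and the stalk is the cohomology of the fiber of
$f_I^{-1}(x)$ over $y$. Each geometric component of this fiber which is
defined over $k_a$ is a split torus of dimension $|I|-1$. It
contributes $(1-q^a)^{|I|-1}$ to the trace, and has $(q^a-1)^{|I|-1}$
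points. The other components contribute to neither. This gives (2).

\bigskip
For an admissible pair, let $\rho:\A^1_{\cal O}\to{\rm Spec}\,{\cal O}$
be the projection and let $C=R\rho_\ast K$. By admissibility and
Abhyankar's lemma, $C$ is lisse and commutes with base change. Define
${\cal M}$ by the distinguished triangle
\begin{equation}
{\cal M}\to\rho^\ast C\to K\to.
\end{equation}
It is lisse outside $\Sigma$, and $R\Gamma(\A^1_{\bar k},{\cal M})=0$.
Let $Y\to\A^1_E$ be a proper morphism extending $g$, with $V_E$ open in
$Y$, and put $Y_t^+=(Y-V_E)\cup Y_t$. The stalk of ${\cal M}$ at
$t\in\overline E$ is the relative cohomology
$R\Gamma(Y_{\overline E},Y_t^+)$.

We need two facts from Hodge theory. The groups $H^i_c(V,g)$ and their
irregular Hodge filtrations are defined for any pair, functorially in
the complex of mixed Hodge modules $Rg_!{\bf Q}$ ([SY]; [FSY] Appendix).

\medskip
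(A) The K\"unneth isomorphism
$H^\ast_c(V,g)\otimes H^\ast_c(V',g')\cong H^\ast_c(V\times V',g+g')$ is
an isomorphism of filtered spaces ([CY]; [Sa] Theorem 3.39). By
functoriality, the cohomology of $\Sym^r(V,g)$ is the filtered space of
${\mathfrak S}_r$-invariants in $H^\ast_c(V,g)^{\otimes r}$, with the
usual sign rule.

(B) For all but finitely many $t\in{\bf C}$ and all integers $i$ and
$\kappa$, we have
$$\dim\Fil^\kappa H^i_c(V,g)=\dim\Fil^\kappa H^i(Y,Y_t^+),$$
where the filtration on the right is Deligne's Hodge filtration ([SY];
[FSY] Appendix; [QZ]). In other words, the integer parts of the Hodge
slopes are the jumps of the Hodge filtration on a general stalk of
${\cal M}$.

\medskip
We call a pair {\it concentrated}, in degree $n$, if it is admissible
and $H^i_c(V,g)=0$ for $i\neq n$. By (A) and Lemma 1.1, a product of
concentrated pairs is concentrated, and its least Hodge slope is the
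sum of those of the factors.

\head{Lemma 1.3.} Let $(V,g)$ be concentrated in degree $n$, and let
$d=\dim H^n_c(V,g)$. On $\A^1_k$ we have ${\cal M}=M[-n]$, where $M$ is
a sheaf with no nonzero section of finite support. The groups
$H^i_c(V_{\bar k},{\cal L}_\psi(g))$ and
$H^i_c(V_{\bar\eta},{\cal L}_\psi(sg))$ vanish for $i\neq n$, and have
dimension $d$ for $i=n$.

\head{Proof.} The affine line has cohomological dimension $1$. So the
vanishing of $R\Gamma(\A^1_{\bar k},{\cal M})$ implies that every
cohomology sheaf ${\cal H}^j({\cal M})$ has zero cohomology on
$\A^1_{\bar k}$. In particular, it has no nonzero section of finite
support. The scheme $\A^1_{\cal O}-\Sigma$ is connected and meets both
fibers. By (B), the generic rank of ${\cal H}^j({\cal M})$ on $\A^1_k$
is thus $d$ for $j=n$ and $0$ otherwise. The first assertion follows.

Since $R\Gamma_c(\A^1_{\bar k},{\cal L}_\psi)=0$, the triangle (3) gives
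$$H^i_c(V_{\bar k},{\cal L}_\psi(g))\cong
H^{i+1-n}_c(\A^1_{\bar k},M\otimes{\cal L}_\psi).$$
On the right, $H^0_c$ vanishes by the first assertion, and $H^2_c$
vanishes because $M$ is tame at $\infty$. The Euler characteristic of
$M$ is $0$, and twisting by ${\cal L}_\psi$ raises the Swan conductor at
$\infty$ from $0$ to $d$. By the Grothendieck-Ogg-Shafarevich formula,
$H^1_c$ has dimension $d$. The same argument applies over $\bar\eta$.

\bigskip
The next lemma is a form of Mazur's inequality which asks for no
integral model.

\head{Lemma 1.4.} Let $E'$ be a finite extension of $E$ whose residue
field has $q'$ elements, and let $\sigma$ be a Frobenius element in its
Galois group. Let $Y$ be a variety over $E'$ and $Y'$ a closed
subvariety. Suppose $H^i(Y,Y')=0$ for $i\neq n$, and
$\Fil^\kappa H^n(Y,Y')=H^n(Y,Y')$ for an integer $\kappa$. Then
$$\Tr\bigl(\sigma,H^n(Y_{\overline E},Y'_{\overline E};\Ql)\bigr)
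\in (q')^\kappa{\bf Z}.$$

\head{Proof.} There are smooth projective varieties $X_j$ over $E'$ and
integers $a_j$ such that
$$\sum_i(-1)^i[H^i(Y,Y')]=\sum_ja_j\sum_i(-1)^i[H^i(X_j)]$$
holds at once in the Grothendieck groups of $\ell$-adic
representations, of $p$-adic representations, and of mixed Hodge
structures. To find them, use the exact sequences of a pair and of a
resolution of singularities, and the Gysin sequences of a normal
crossing compactification. Then replace each twist $[H^\ast(Z)(-1)]$ by
$[H^\ast(Z\times{\bf P}^1)]-[H^\ast(Z)]$.

Let $W$ be the semisimplification of
$H^n(Y_{\overline E},Y'_{\overline E};{\bf Q}_p)$. Each of its
constituents occurs in the cohomology of some $X_j$. By the comparison
theorem of $p$-adic Hodge theory ([T], together with de Jong's
alterations), $W$ is potentially semistable, and $D_{\rm dR}(W)$ has the
Hodge numbers of $H^n(Y,Y')$. So
$\Fil^\kappa D_{\rm dR}(W)=D_{\rm dR}(W)$. The part of $D_{\rm pst}(W)$
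of least Frobenius slope is stable under the monodromy operator. By weak
admissibility, this slope is at least $\kappa$. So the trace of $\sigma$
in the Weil-Deligne representation of $W$ is divisible by
$(q')^\kappa$.

By Ochiai's theorem ([O] Theorems B and D), the alternating trace of
$\sigma$ on the $\ell$-adic cohomology of a smooth proper variety is an
integer, equal to the alternating trace on $D_{\rm pst}$ of its $p$-adic
cohomology. Applying this to the $X_j$ completes the proof.

\head{Lemma 1.5.} Let $(V,g)$ be a concentrated pair whose Hodge slopes
are all at least an integer $\kappa$. Then
$$\ord_qS_1(V)\geq\kappa,\qquad
\ord_q\bigl(S_1(V)-S_1^\infty(V)\bigr)>\kappa.$$

\head{Proof.} Let $N=M(\kappa)$ be the Tate twist of the sheaf in Lemma
1.3. Call a Frobenius module integral if its eigenvalues are algebraic
integers. We show that $N$ is integral at every point of $\A^1_k$ and at
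infinity.

Let $W=\A^1_k-\Sigma$ and let $x\in W(k_a)$. Lift $x$ to an integer $t$
of the unramified extension of $E$ of degree $a$, avoiding the finitely
many exceptions in (B). The section $t$ misses $\Sigma$. So $M_x$ is
isomorphic to $H^n(Y_{\overline E},Y_t^+;\Ql)$, compatibly with
Frobenius. By (B) and Lemma 1.4, the trace of Frobenius on $N_x$ is an
integer. As $a$ is arbitrary, the same holds for all powers of
Frobenius. Hence $N$ is integral on $W$.

By Deligne's integrality theorem ([SGA 7] XXI 5.2.2), the cohomology
with compact support of an integral sheaf is integral. Lemma 1.3 gives
$H^0_c(\A^1_{\bar k},N)=0$, and so an injection
$$\bigoplus_{x\in\Sigma(\bar k)}N_x\hookrightarrow H^1_c(W_{\bar k},N).$$
Hence $N$ is integral at the points of $\Sigma$.

By Grothendieck's monodromy theorem, there is a finite \'etale cover $W'$
of a dense open subset of $W$ such that the inertia group $G$ at a point
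above $\infty$ acts unipotently on $N$. We have an exact sequence
$$H^0(W'_{\bar k},N)\to\bigoplus_wN^{G_w}\to H^1_c(W'_{\bar k},N),$$
where $G_w$ runs over the inertia groups of the boundary points of $W'$.
The first term embeds in a sum of stalks, and the last is integral by
Deligne's theorem. So $N^G$ is integral. The kernels of the powers of
the logarithm of monodromy filter $N$, with graded pieces contained in
$N^G(-j)$ for $j\geq0$. So the eigenvalues of each $\Phi_x$ on $N$ are
algebraic integers.

Let $\gamma$ be the trace of Frobenius on $C$. By (3) and the above,
$$\nu_1(x)\equiv\gamma\pmod{q^\kappa}\quad(x\in k),\qquad
\nu_1^\infty(x)\equiv\gamma\pmod{q^\kappa}\quad(x\in k^\ast).$$
Now we have
\begin{align*}
S_1(V)&=\sum_{x\in k}(\nu_1(x)-\gamma)\psi(x),\\
S_1(V)-S_1^\infty(V)&=
\sum_{x\in k^\ast}(\nu_1(x)-\nu_1^\infty(x))(\psi(x)-1).
\end{align*}
Each $\psi(x)$ is a $p$-th root of unity, so $\psi(x)-1\in\m$. Both
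estimates follow.

\bigskip
We can now prove Theorem 0.1. The pair $(\Gm,t)$ has good reduction. It
is concentrated in degree $1$ with the single Hodge slope $0$, and has
$S_a=S_a^\infty=-1$. Multiplying $(U,f)$ by it changes neither the two
polynomials nor the Hodge slopes. So we may replace $(U,f)$ by a pair
concentrated in odd degree $n$.

Let $H=H^n_c(U_{\bar k},{\cal L}_\psi(f))$ and
$H^\infty=H^n_c(U_{\bar\eta},{\cal L}_\psi(sf))$. By the trace formula
and Lemmas 1.2 and 1.3,
$$L(T)=\det(1-T\,{\rm Frob},H),\qquad L^\infty(T)=\det(1-T\Phi,H^\infty)$$
are polynomials of degree $b$. Let $(V,g)=\Sym^r(U,f)$ with
$1\leq r\leq b$. Since $n$ is odd, in each of our three theories the
cohomology of $(V,g)$ is the $r$-th exterior power of that of $(U,f)$,
placed in degree $nr$. By (A) and Lemma 1.1, $(V,g)$ is concentrated and
its least Hodge slope is $h_r$. Moreover
\begin{align*}
S_1(V)&=(-1)^r\Tr({\rm Frob},\wedge^rH)=c_r,\\
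S_1^\infty(V)&=(-1)^r\Tr(\Phi,\wedge^rH^\infty)=c_r^\infty.
\end{align*}
Apply Lemma 1.5 to $(V,g)^m$ with $\kappa=mh_r$. We get
$$\ord_q(c_r^m)\geq mh_r,\qquad
\ord_q\bigl(c_r^m-(c_r^\infty)^m\bigr)>mh_r.$$
So $c_r$ and $c_r^\infty$ both have valuation at least $h_r$, and
equality holds for one if and only if it holds for the other. On each
edge of the Hodge polygon, a Newton polygon meets it in the convex hull
of those points $(r,h_r)$ of the edge at which equality holds. This
gives the last assertion of the theorem.

Finally suppose $m\mid p-1$. The case $m=1$ is already done, so let
$m\geq2$. The pair $(\A^1,t^m)$ has good reduction and is concentrated,
with Hodge slopes $1/m,\ldots,(m-1)/m$. For it, $S_1$ and $S_1^\infty$
are the same number $\tau$, the sum of the Gauss sums of the nontrivial
characters of $k^\ast$ of order dividing $m$. By Stickelberger's theorem
these Gauss sums have valuations $1/m,\ldots,(m-1)/m$, so
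$\ord_q\tau=1/m$. Choose an integer $e\geq0$ such that $h_r+e/m$ is an
integer. Lemma 1.5 for $(V,g)\times(\A^1,t^m)^e$ gives
$$\ord_q\bigl((c_r-c_r^\infty)\tau^e\bigr)>h_r+e/m.$$
Theorem 0.1 is proved.

\bigskip
For the applications, let ${\bf L}$ be the class of the affine line and
put
$$\xi=[U]-{\bf L}\sum_I(1-{\bf L})^{|I|-1}[D_I^\circ].$$
This is a ${\bf Z}[{\bf L}]$-linear combination of the smooth projective
${\cal O}$-schemes $D_J=\bigcap_{j\in J}D_j$, where $D_\emptyset=X$. Its
number of points $\#\xi(k_a)$ and its Hodge-Deligne polynomial
$e(\xi;u,v)$ are defined by additivity.

\head{Lemma 1.6.} In the situation of Theorem 0.1, suppose the monodromy
of $M_t$ around $\infty$ is unipotent. Then $S_a^\infty=\#\xi(k_a)$, and
$(-1)^ne(\xi;u,v)$ is the generating polynomial of the Hodge numbers of
the limit mixed Hodge structure. In particular, with
$m_j=\lfloor\lambda_j\rfloor$, we have
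$$(-1)^ne(\xi;u,1)=\sum_ju^{m_j}.$$

\head{Proof.} Since ${\cal M}$ is lisse and tame around the section
$\infty$, the inertia at $\infty$ acts unipotently on the special fiber
too. The elements $\Phi_x$ $(x\in k_a^\ast)$ differ from one another by
elements of inertia. So by (3), $\nu_a^\infty(x)$ does not depend on $x$.
Summing (2) over $x$ and dividing by $q^a-1$ gives
$$\nu_a^\infty(x)=\sum_I(1-q^a)^{|I|-1}\#D_I^\circ(k_a).$$
As $\sum_{x\neq0}(\psi_a(x)-1)=-q^a$, formula (1) becomes
$S_a^\infty=\#\xi(k_a)$.

We compute $H^\ast(Y,Y-U)$ by taking the direct image to $X$. Along
$D_I^\circ$ its cohomology sheaves are the exterior powers of
${\bf Q}(-1)^{|I|}$, and along components with $e_i=0$ they vanish. So
$H^\ast(Y,Y-U)$ has the Hodge-Deligne polynomial of
$$[U]+\sum_I(1-{\bf L})^{|I|}[D_I^\circ].$$
By the formula for the nearby fiber ([DL]), the unipotent part of the
limit of $H^\ast_c(U\cap f^{-1}(t))$ has the Hodge-Deligne polynomial of
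$\sum_I(1-{\bf L})^{|I|-1}[D_I^\circ]$. The difference of these two
classes is $\xi$, so the second assertion follows from (3). The last
follows from (B), because the dimensions of the Hodge filtration do not
change in the limit.

\bigskip
We turn to Theorem 0.2. By Lemma 1.6, the limit has types $(m_j,m_j)$,
and $L^\infty$ is the zeta function of $\xi$. By the Weil conjectures
and smooth proper base change for the $D_J$, the reciprocal roots
$\beta_j$ of the polynomial $L^\infty(T)^{(-1)^{n-1}}\in{\bf Z}[T]$ are
algebraic integers, and can be numbered so that $\beta_j$ is pure of
weight $2m_j$.

We show by induction on $w$ that every root of weight $2w$ is $q^w$ times
a root of unity. Let $\beta_1,\ldots,\beta_r$ be the roots of smaller
weight, and let $\beta$ be a root of weight $2w$. The Newton polygon lies
on or above the Hodge polygon, so
$$\ord_q(\beta_1\cdots\beta_r\beta)\geq h_{r+1}\geq m_1+\cdots+m_r+w.$$
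By the induction hypothesis, $\ord_q\beta\geq w$. The same applies to
every conjugate of $\beta$. So $\beta/q^w$ is an algebraic integer all of
whose conjugates have absolute value $1$, and it is a root of unity.

Thus $\beta_j=\zeta_jq^{m_j}$. The inequality $\sum m_j\geq h_b$ now
forces $\lambda_j=m_j$ for all $j$. So $L^\infty$ is ordinary, and by
Theorem 0.1 so is $L$. All $h_r$ are integers, and hence
$$c_r/q^{h_r}\equiv c_r^\infty/q^{h_r}\pmod\m.$$
On the edge of slope $w$, these residues are the coefficients of a
polynomial whose reciprocal roots are the residues of $\alpha/q^w$, where
$\alpha$ runs over the reciprocal roots of slope $w$. These residues are
therefore the same for $L$ and $L^\infty$. Theorem 0.2 follows.

\bigskip
To deduce Corollary 0.3, note first that the Frobenius eigenvalues on
$H^{2i}(F)$ have weight $2i$, are permuted by Galois conjugation, and
have slope at least $i$ by Mazur's inequality. So they too are $q^i$
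times roots of unity. Enlarge the number field so that, for $l=3$ and
$l=5$, it contains the $l$-th roots of unity and its Galois group acts
trivially modulo $l$ on the ${\bf Z}_l$-cohomology of $F$ and of all the
$D_J$. At a given prime of good reduction, choose $l\in\{3,5\}$ different
from $p$. Then $q$ and all the Frobenius eigenvalues in question are
congruent to $1$ modulo $l$. A root of unity congruent to $1$ modulo $l$
equals $1$. Hence
$$L^\infty(T)^{(-1)^{n-1}}=\prod_i(1-q^iT)^{b_{2i}(F)}=Z(F,T)^{-1},$$
and Theorem 0.2 gives the corollary.

\bigskip
It remains to prove Theorem 0.4. In (i) the fiber at infinity is reduced
with normal crossings, so the monodromy is unipotent and Lemma 1.6
applies. Since the $D_J$ are ordinary, the slopes of the zeta function of
$\xi$ are read off from $e(\xi;u,1)$. So the Newton slopes of
$L^\infty(T)^{(-1)^{n-1}}$ are the $m_j$. As before, this forces
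$\lambda_j=m_j$. Thus $L^\infty$ is ordinary, and so is $L$.

For (ii), let $X$ be the blow-up of ${\bf P}^n$ along $B$. Then $f=P/Q$ is
a morphism to ${\bf P}^1$, and its fiber at infinity is isomorphic to $D$.
The complement $U$ of this fiber has good reduction. It is the disjoint
union of ${\bf P}^n-D$ and $B\times\A^1$, and on the second piece $f$ is
the projection to $\A^1$. This piece contributes neither to $S_a$ nor to
$H^\ast_c(U,f)$. Since ${\bf P}^n-D$ is smooth and affine, we get
$H^i_c(U,\pm f)=0$ for $i<n$. Since $f$ is proper on $U$, the group
$H^i_c(U,f)$ is dual to $H^{2n-i}_c(U,-f)$. So the cohomology lies in
degree $n$. We have
$$\xi=[{\bf P}^n]-(1+{\bf L})[D]+{\bf L}[B].$$
Let $R_D(T)$ and $R_B(T)$ be the polynomials $\det(1-T\,{\rm Frob})$ on
the primitive middle cohomology of $D$ and $B$. The non-primitive classes
cancel in $\xi$, so Lemma 1.6 gives
$$L^\infty(T)^{(-1)^{n-1}}=R_D(T)\,R_D(qT)\,R_B(qT).$$
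It also shows that the $m_j$ are the Hodge slopes of these three factors
taken together. The Newton polygon of each factor lies on or above its
Hodge polygon and has the same end points. So once more $\lambda_j=m_j$,
and $L^\infty$ is ordinary if and only if each factor is, that is, if and
only if $D$ and $B$ are ordinary. An application of Theorem 0.1 ends the
proof.

\bigskip
\bigskip
\noindent{\bf References.}

\begingroup
\parindent=0pt \parskip=8pt

[AS] A. Adolphson and S. Sperber, {\it Exponential Sums and Newton
Polyhedra: Cohomology and Estimates}, Ann. of Math. 130 (1989), 367-406.

[AKO] D. Auroux, L. Katzarkov and D. Orlov, {\it Mirror Symmetry for del
Pezzo Surfaces: Vanishing Cycles and Coherent Sheaves}, Invent. Math. 166
(2006), 537-582.

[BPS] S. Bai, D. Pomerleano and P. Seidel, {\it $P$-adic Gamma Classes and
Overconvergent Frobenius Structures for Quantum Connections},
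arXiv:2509.26295.

[CY] K.-C. Chen and J.-D. Yu, {\it The K\"unneth Formula for the Twisted
de Rham and Higgs Cohomologies}, SIGMA 14 (2018), 055.

[DL] J. Denef and F. Loeser, {\it Motivic Igusa Zeta Functions}, J.
Algebraic Geom. 7 (1998), 505-537.

[FSY] J. Fres\'an, C. Sabbah and J.-D. Yu, {\it Hodge Theory of
Kloosterman Connections}, Duke Math. J. 171 (2022), 1649-1747.

[FW] L. Fu and D. Wan, {\it Mirror Congruence for Rational Points on
Calabi-Yau Varieties}, Asian J. Math. 10 (2006), 1-10.

[KKP] L. Katzarkov, M. Kontsevich and T. Pantev, {\it
Bogomolov-Tian-Todorov Theorems for Landau-Ginzburg Models}, J.
Differential Geom. 105 (2017), 55-117.

[KS] M. Kontsevich and Y. Soibelman, {\it Cohomological Hall Algebra,
Exponential Hodge Structures and Motivic Donaldson-Thomas Invariants},
Commun. Number Theory Phys. 5 (2011), 231-352.

[KM] J. Kramer-Miller, {\it $p$-adic Estimates of Exponential Sums on
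Curves}, Algebra Number Theory 15 (2021), 141-171.

[KU] J. Kramer-Miller and J. Upton, {\it Newton Polygons of Sums on Curves
I: Local-to-Global Theorems}, arXiv:2110.08656.

[L] G. Laumon, {\it Transformation de Fourier, Constantes d'\'Equations
Fonctionnelles et Conjecture de Weil}, Publ. Math. IHES 65 (1987),
131-210.

[N] C. Nakayama, {\it Nearby Cycles for Log Smooth Families}, Compositio
Math. 112 (1998), 45-75.

[O] T. Ochiai, {\it $l$-Independence of the Trace of Monodromy}, Math.
Ann. 315 (1999), 321-340.

[QZ] Y. Qin and D. Zhang, {\it Classical and Irregular Hodge Numbers},
arXiv:2603.06040.

[Sa] C. Sabbah, {\it Irregular Hodge Theory}, M\'em. Soc. Math. Fr. 156
(2018).

[SY] C. Sabbah and J.-D. Yu, {\it On the Irregular Hodge Filtration of
Exponentially Twisted Mixed Hodge Modules}, Forum Math. Sigma 3 (2015), e9.

[SGA 1] A. Grothendieck, {\it Rev\^etements \'Etales et Groupe
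Fondamental}, Lecture Notes in Mathematics 224, Springer-Verlag, 1971.

[SGA $4\frac12$] P. Deligne et al., {\it Cohomologie \'Etale}, Lecture
Notes in Mathematics 569, Springer-Verlag, 1977.

[SGA 7] A. Grothendieck, P. Deligne and N. Katz, {\it Groupes de
Monodromie en G\'eom\'etrie Alg\'ebrique}, Lecture Notes in Mathematics
288 and 340, Springer-Verlag, 1972-1973.

[Sh] Y. Shamoto, {\it Hodge-Tate Conditions for Landau-Ginzburg Models},
Publ. Res. Inst. Math. Sci. 54 (2018), 469-515.

[Sp] S. Sperber, {\it Congruence Properties of the Hyperkloosterman Sum},
Compositio Math. 40 (1980), 3-33.

[T] T. Tsuji, {\it $p$-adic \'Etale Cohomology and Crystalline Cohomology
in the Semi-stable Reduction Case}, Invent. Math. 137 (1999), 233-411.

[W1] D. Wan, {\it Newton Polygons of Zeta Functions and $L$ Functions},
Ann. of Math. 137 (1993), 249-293.

[W2] D. Wan, {\it Mirror Symmetry for Zeta Functions},
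arXiv:math.AG/0411464.

[XZ] D. Xu and X. Zhu, {\it Bessel $F$-isocrystals for Reductive Groups},
Invent. Math. 227 (2022), 997-1092.

[Y] J.-D. Yu, {\it Irregular Hodge Filtration on Twisted de Rham
Cohomology}, Manuscripta Math. 144 (2014), 99-133.

\endgroup

\end{document}
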